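\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Neumann Riesz means of order less than one half]
{Semiclassical lower bounds for Neumann Riesz means of order less than one half}
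\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This work addresses the range of Riesz exponents $\gamma$ for which Kr\"oger's
semiclassical lower bound for the Neumann Laplacian holds on arbitrary domains.
The classical range is $\gamma\ge1$, and the case $\gamma=0$ is P\'olya's conjecture.
In every dimension $d\ge2$ we find $\gamma_d<1/2$ such that the bound holds for all
$\gamma\ge\gamma_d$ and all bounded open sets, with Weyl's constant and with a positive
remainder of optimal order. The proof compares two estimates involving the same nonlocal
perimeter. The first one bounds the possible deficit in P\'olya's inequality by following
the rotation of a Lagrangian plane. The second one produces a surplus in the Riesz mean
of order $1/2$ by applying a trace formula in a moving frame. An application is given
to P\'olya's conjecture for cylinders with arbitrary base.
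\end{abstract}

\keywords{Neumann Laplacian, Riesz means, P\'olya's conjecture, Kr\"oger's inequality,
Lagrangian planes, trace formulas}
\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{Overview}
This work deals with lower bounds for the spectrum of the Neumann Laplacian that hold on
every domain, at every energy, and with the constant of Weyl's law. For a bounded open set
$\Omega\subset\R^d$, $d\ge2$, let $N_\Omega(\lambda)\in[0,\infty]$ be the supremum of the
dimensions of subspaces of $H^1(\Omega)$ on which the form
$\int_\Omega(|\nabla u|^2-\lambda|u|^2)$ is negative definite. For $\gamma>0$ we put
\begin{equation}\label{riesz}
R_\gamma(\Omega,\lambda):=\gamma\int_0^\lambda(\lambda-\mu)^{\gamma-1}N_\Omega(\mu)\,d\mu,
\qquad R_0(\Omega,\lambda):=N_\Omega(\lambda).
\end{equation}
If the Neumann spectrum consists of eigenvalues $0=\mu_1\le\mu_2\le\dots$, then
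$N_\Omega(\lambda)$ counts those below $\lambda$ and
$R_\gamma(\Omega,\lambda)=\sum_j(\lambda-\mu_j)_+^\gamma$. The inequality in question is
\begin{equation}\label{kroger}
R_\gamma(\Omega,\lambda)\ge L_{\gamma,d}\,|\Omega|\,\lambda^{\gamma+d/2},
\qquad L_{\gamma,d}:=(2\pi)^{-d}\int_{|\xi|<1}(1-|\xi|^2)^\gamma\,d\xi .
\end{equation}
By Weyl's law the constant cannot be increased. By the argument of M.~Aizenman and
E.~Lieb \cite{AL}, the inequality becomes stronger as $\gamma$ decreases.

For $\gamma=0$, inequality \eqref{kroger} is the Neumann part of P\'olya's conjecture.
It was proved for tiling domains by G.~P\'olya \cite{Po} and R.~Kellner \cite{Ke}, and
for the disk and circular sectors by N.~Filonov, M.~Levitin, I.~Polterovich and D.~Sher
\cite{FLPS}. For $\gamma\ge1$ it holds on all domains by a theorem of P.~Kr\"oger
\cite{Kr}, see also A.~Laptev \cite{La}. This is the counterpart of the Dirichlet bound
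of F.~Berezin \cite{Be} and P.~Li and S.-T.~Yau \cite{LY}. We refer to \cite{FLW} for
a detailed account.

The standard proofs use convexity of the function $\mu\mapsto(\lambda-\mu)_+^\gamma$,
which fails for $\gamma<1$. The earlier work closest to ours is that of R.~Frank and
S.~Larson \cite{FL}, who showed that on \emph{convex} domains \eqref{kroger} extends to
some exponents less than one. To our knowledge, it has remained open whether any exponent
less than one is admissible for general domains. The exponent $1/2$ is of special interest
here. Laptev \cite{La} proved that $\Omega\times\omega$ satisfies P\'olya's inequality
whenever $\omega\subset\R^m$ does and $m\ge2$. His argument uses \eqref{kroger} with
$\gamma=m/2$, and so it leaves out the cylinders $\Omega\times(0,\ell)$. Thin products
were treated by X.~He and Z.~Wang \cite{HW}. In this paper we answer both questions and
show that $1/2$ is not the end of the admissible range.

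\subsection{Description of main results}
Our main result, Theorem \ref{main}, provides constants $\gamma_d\in(0,1/2)$ and $c_d>0$,
depending only on $d$, such that
\begin{equation}\label{intro-main}
R_\gamma(\Omega,\lambda)\ge L_{\gamma,d}\,|\Omega|\,\lambda^{\gamma+d/2}
\Big(1+\frac{c_d}{1+|\Omega|^{1/d}\lambda^{1/2}}\Big)
\end{equation}
for all $\gamma\ge\gamma_d$, all $\lambda>0$, and all bounded open sets $\Omega$. No
convexity, connectedness or boundary regularity is assumed. For large $\lambda$ the
remainder has the order of the second term in Weyl's law. The uniform improvement of
Kr\"oger's bound obtained for $\gamma\ge1$ by R.~Frank, S.~Larson and P.~Pfeiffer
\cite{FLP} is exponentially small in this regime.

Let us outline the proof. By scaling we may take $\lambda=1$. We measure the boundary
of $\Omega$ at the scale of the wavelength by the nonlocal perimeter
\begin{equation}\label{defP}
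\cP(\Omega):=\int_{\R^d}\min\{|\zeta|^2,1\}\,|\widehat\chi(\zeta)|^2\,d\zeta,
\qquad \chi:=\mathbf 1_\Omega .
\end{equation}
In Theorems \ref{zero} and \ref{half} we establish the two estimates
\begin{align}
N_\Omega(1)&\ge L_{0,d}\,|\Omega|-C_1\,\cP(\Omega),\label{intro-zero}\\
R_{1/2}(\Omega,1)&\ge L_{1/2,d}\,|\Omega|+c_1\,\cP(\Omega),\label{intro-half}
\end{align}
with positive constants depending only on $d$. A suitable multiple of the Riesz mean of
order slightly less than $1/2$ equals $R_{1/2}$ plus a positive combination of counting
functions of small total weight. The surplus in \eqref{intro-half} therefore pays for
the deficit allowed by \eqref{intro-zero}.

In both estimates we single out one coordinate $t$ and use trial functions that are
band-limited, or nearly so, in the other coordinates. This reduces matters to matrix
Sturm--Liouville forms in $t$. The reduction follows the lifting method of A.~Laptev and
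T.~Weidl \cite{LW}, and the trial functions are built from Kr\"oger's plane waves.
For \eqref{intro-zero} we use the matrix Pr\"ufer angle of F.~Atkinson \cite{At}, that is,
the rotation of a Lagrangian plane, cf.\ V.~Arnold \cite{Ar}. It is important that no
logarithm is lost. Such a logarithm appears in the remainder estimates obtained by
bracketing, see Yu.~Netrusov and Yu.~Safarov \cite{NS}.

For \eqref{intro-half} we use the first trace formula for matrix Schr\"odinger operators
\cite{LW}. Applied to band-limited functions, it gives the leading term and nothing more,
and for general potentials it has no analogue below the order $1/2$, see Remark
\ref{barrier}. To gain the second term we let the trial space depend on $t$. Namely, we
add to a band-limited function $v$ a high-frequency term $w\cdot\nabla'v$, much like a
corrector in homogenization. The gain is linear in the vector field $w$, whereas the cost
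is quadratic.

We stress that P\'olya's conjecture itself is not proved here for general domains. The
number $\gamma_d$ could be computed from the proof, but it is close to $1/2$. We make no
claim about Dirichlet boundary conditions.

\subsection{Summary of applications}
We record two consequences.

$\bullet$ P\'olya's inequality for Neumann eigenvalues holds on every cylinder
$\Omega\times(0,\ell)$ with a bounded open base and arbitrary height. It also holds on
cylinders with parallel curved ends, see Corollary \ref{cyl}.

$\bullet$ On every bounded open set, the semiclassical lower bound holds for a fixed
positive combination of $N_\Omega(\lambda)$ and $\lambda^{-1/2}R_{1/2}(\Omega,\lambda)$,
see Theorem \ref{main}\,(2). This is a bound with Weyl's constant for the trace of a
\emph{discontinuous} function of the Neumann Laplacian.

\smallskip
{\bf Organization of the paper.} Section \ref{sec-ode} contains two index inequalities
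for matrix Sturm--Liouville forms. In Section \ref{sec-per} we discuss the functional
$\cP$. Estimates \eqref{intro-zero} and \eqref{intro-half} are proved in Section
\ref{sec-bounds}. In Section \ref{sec-main} we derive the main theorem and treat cylinders.

\smallskip
{\bf Notation.} The letters $c$ and $C$ denote positive constants that depend only on $d$
and may change from line to line. The Fourier transform is unitary, and $m(D)$ is the
Fourier multiplier with symbol $m$. We write $\|\cdot\|$ for $L^2$ norms and operator
norms, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. For a quadratic form
$\mathfrak q$, the index $\ind\mathfrak q$ is the supremum of the dimensions of subspaces
on which $\mathfrak q$ is negative definite. If $\mathfrak q_1[Tf]\le\mathfrak q_2[f]$ for
a linear map $T$ and all $f$, then $\ind\mathfrak q_1\ge\ind\mathfrak q_2$. Indeed, $T$ is
injective on every subspace on which $\mathfrak q_2$ is negative definite.

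\section{Index inequalities for matrix Sturm--Liouville forms}\label{sec-ode}

In this section we collect the one-dimensional estimates used below. Their essential
feature is that they contain no error term depending on the size $r$ of the matrices.

\begin{proposition}\label{prufer}
Let $Y$ be a positive definite $r\times r$ matrix. Let $B$ and $K$ be bounded measurable
functions on $[a,b]$ with values in Hermitian $r\times r$ matrices, such that $K(t)\ge0$
and $B(t)\le Y+K(t)$. Then the form
\[
\mathfrak q[f]:=\int_a^b\big(\langle Y^{-1}f',f'\rangle-\langle Bf,f\rangle\big)\,dt,
\qquad f\in H^1((a,b),\C^r),
\]
satisfies
\[
\ind\mathfrak q\ge\frac1\pi\int_a^b\tr\big(B(t)-K(t)\big)\,dt .
\]
\end{proposition}

\begin{proof}
For $s\in\R$ let the matrices $X(t,s)$ and $Z(t,s)$ solve
\[
X'=YZ,\qquad Z'=-(B+s)X,\qquad X(a,s)=I,\quad Z(a,s)=0 .
\]
The matrix $X^*Z-Z^*X$ does not depend on $t$, and hence vanishes. Put $E_\pm:=X\pm iZ$.
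Then $E_\pm^*E_\pm=X^*X+Z^*Z=:\Gamma$. The matrix $\Gamma$ is positive definite by
uniqueness for the initial value problem. Thus $U:=E_-E_+^{-1}$ is unitary. If $\partial$
stands for $\partial_t$ or $\partial_s$, a direct computation gives
\begin{equation}\label{dU}
-iU^*\partial U=2\,(E_+^{-1})^*\big(Z^*\partial X-X^*\partial Z\big)E_+^{-1}.
\end{equation}
Let $\Theta(t,s)$ be the continuous branch of $\arg\det U(t,s)$ with $\Theta(a,s)=0$.

{\bf Step 1.} We estimate the total rotation at $s=0$. Adding the identities
$E_\pm\Gamma^{-1}E_\pm^*=I$ we get $X\Gamma^{-1}X^*+Z\Gamma^{-1}Z^*=I$. The matrix
$Q:=B-K$ satisfies $Q\le Y$ and $Q\le B$. Therefore \eqref{dU} yields, for almost all $t$,
\[
\partial_t\Theta(t,0)=2\tr\big((Z^*YZ+X^*BX)\Gamma^{-1}\big)
\ge2\tr\big(Q(Z\Gamma^{-1}Z^*+X\Gamma^{-1}X^*)\big)=2\tr Q .
\]
Hence $\Theta(b,0)\ge2\int_a^b\tr Q\,dt$.

{\bf Step 2.} We show that $\ind\mathfrak q\ge\Theta(b,0)/(2\pi)$. Choose $s_0<0$ with
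$B+s_0\le-I$. For $s=s_0$ one has $(X^*Z)'=Z^*YZ-X^*(B+s_0)X>0$. So for $t>a$ the matrix
$X$ is invertible and $M:=ZX^{-1}$ is positive definite. Consequently
$U=(I-iM)(I+iM)^{-1}$ has eigenvalues with arguments in $(-\pi,0)$. By continuity in $t$,
the sum of these arguments equals $\Theta(t,s_0)$.

The family $U(b,\cdot)$ is analytic. By Rellich's theorem \cite[Section II.6]{Ka}, its
eigenvalues can be written as $e^{i\theta_j(s)}$, $1\le j\le r$, with real analytic
$\theta_j$ such that $\theta_j(s_0)\in(-\pi,0)$. Then $\sum_j\theta_j(s)=\Theta(b,s)$ for
all $s$. The differential equations give $(Z^*\partial_sX-X^*\partial_sZ)'=X^*X$. Thus the
right-hand side of \eqref{dU} is positive definite for $\partial=\partial_s$ and $t=b$,
and each $\theta_j$ is strictly increasing.

Since $U-I=-2iZE_+^{-1}$, the number of $j$ with $\theta_j(s)\in2\pi\mathbb Z$ equals
$\dim\ker Z(b,s)$. This is the dimension of the space of solutions of
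\[
-Y^{-1}f''-Bf=sf,\qquad f'(a)=f'(b)=0,
\]
which is the eigenvalue problem associated with $\mathfrak q$. Counting the eigenvalues
$s\in(s_0,0)$ we obtain
\[
\ind\mathfrak q\ge\sum_{j=1}^r\#\{l\in\mathbb Z:\ 0\le2\pi l<\theta_j(0)\}
\ge\sum_{j=1}^r\frac{\theta_j(0)}{2\pi}=\frac{\Theta(b,0)}{2\pi}.\qedhere
\]
\end{proof}

The next assertion is known. In the scalar case it follows from the trace formulas of
V.~Zakharov and L.~Faddeev \cite{ZF}, see V.~Glaser, H.~Grosse and A.~Martin \cite{GGM}
and U.-W.~Schmincke \cite{Sc}. The matrix version is contained in \cite{LW}.

\begin{proposition}\label{trace}
Let $V$ be a bounded, measurable, compactly supported function on $\R$ with values in
Hermitian $r\times r$ matrices. For $\kappa\ge0$ put
\[
\mathfrak s_\kappa[f]:=\int_\R\big(|f'|^2+\kappa^2|f|^2-\langle Vf,f\rangle\big)\,dt,
\qquad f\in H^1(\R,\C^r).
\]
Then $\int_0^\infty\ind\mathfrak s_\kappa\,d\kappa\ge\frac14\int_\R\tr V(t)\,dt$.
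\end{proposition}

\begin{proof}
The left-hand side equals $\sum_j\kappa_j$, where $-\kappa_j^2$ are the negative
eigenvalues of $-d^2/dt^2-V$, counted with multiplicity. For smooth $V$, the first trace
identity of \cite{LW} reads
\[
\sum_j\kappa_j=\frac14\int_\R\tr V\,dt+\frac1{2\pi}\int_\R\log|\det A(k)|\,dk .
\]
Here $A(k)$ is the inverse of the transmission matrix, and $|\det A(k)|\ge1$ for real
$k\ne0$. This proves the assertion for smooth $V$.

In general, let $V_\varepsilon$ be mollifications of $V$. They have a common bound and
supports in a common interval, so their numbers of negative eigenvalues are uniformly
bounded. Moreover,
$|\int\langle(V-V_\varepsilon)f,f\rangle\,dt|\le\|V-V_\varepsilon\|_{L^1}\|f\|_{H^1}^2$.
Hence the min--max values converge, and we may pass to the limit.
\end{proof}

\begin{remark}\label{barrier}
Proposition \ref{trace} has no analogue with the semiclassical constant for $\gamma<1/2$.
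The potential $V(t)=2\cosh^{-2}t$ has the single negative eigenvalue $-1$, whereas
\[
L_{\gamma,1}\int_\R V^{\gamma+1/2}\,dt=\frac{2^{\gamma-1/2}}{\gamma+1/2}>1
\qquad\text{for }0\le\gamma<1/2 .
\]
Thus lifting a one-dimensional inequality for general potentials cannot by itself give
an exponent less than $1/2$.\hfill$\Diamond$
\end{remark}

\section{A nonlocal perimeter}\label{sec-per}

In this section we show that $\cP(\Omega)$ is controlled by the high frequencies of $\chi$
alone. We also show that it controls the error made in replacing $\chi$ by a smooth
function. Both facts rely on $\chi$ taking only the values $0$ and $1$. The next
hypothesis is in force for the remainder of the paper.

\begin{hypothesis}\label{hyp}
The set $\Omega\subset\R^d$, $d\ge2$, is nonempty, bounded and open, and
$\chi=\mathbf 1_\Omega$.
\end{hypothesis}

\begin{proposition}\label{geom}
Put $\cT:=\int_{|\zeta|>5}|\widehat\chi(\zeta)|^2\,d\zeta$. Then the following assertions
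hold.

(1) There are a function $\eta\in C_c^\infty(\R^d)$ and a bounded measurable set $S$ such
that $0\le\eta\le1$ and $|\nabla\eta|\le C$ everywhere, $\eta=\chi$ and $\nabla\eta=0$
outside $S$, and
\begin{equation}\label{eta}
|S|+\int_{\R^d}\big(|\zeta|^{3/2}+|\zeta|^2\big)|\widehat\eta(\zeta)|^2\,d\zeta\le C\,\cT .
\end{equation}

(2) One has $\cT\le\cP(\Omega)\le C\,\cT$ and
$\cP(\Omega)\ge c\,|\Omega|\,(1+|\Omega|^{1/d})^{-1}$.

(3) One has $\cP(\rho\Omega)\le\cP(\Omega)$ for $0<\rho\le1$.
\end{proposition}

\begin{proof}
(1) Fix an even $\psi\in C_c^\infty(\R^d)$ with $0\le\psi\le1$ and $\psi(\zeta)=1$ for
$|\zeta|\le5$. The function $g:=\psi(D)\chi$ is real valued and tends to zero at infinity.
It satisfies $|\nabla g|\le C$ and $\|\chi-g\|^2\le\cT$. Divide $\R^d$ into a grid of
closed cubes of side $h$. We choose $h\in(0,1]$, depending only on $d$, so small that $g$
varies by at most $1/4$ on the union of any two cubes with a common face. Let $G$ be the
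union of the finitely many cubes at whose centers $g\ge1/2$.

We have $g\ge1/4$ on $G$ and $g\le3/4$ outside $G$. Thus $|\chi-g|\ge1/4$ on the symmetric
difference $G\triangle\Omega$, and $|G\triangle\Omega|\le16\,\cT$. Next, suppose that two
cubes have a common face and exactly one of them belongs to $G$. Then $1/4\le g\le3/4$ on
both cubes, and again $|\chi-g|\ge1/4$ there. Hence $\partial G$ consists of at most
$C\,\cT$ faces.

Let $\eta$ be the convolution of $\mathbf 1_G$ with a fixed nonnegative mollifier supported
in the unit ball, and put
\[
S:=(G\triangle\Omega)\cup\{x:\operatorname{dist}(x,\partial G)\le1\}.
\]
Then $|S|\le C\,\cT$, and $\eta$ has the stated pointwise properties. In particular,
$\|\nabla\eta\|^2+\|\nabla\eta\|_{L^1}\le C\,\cT$. Since $0\le\eta\le1$, this implies
$\|\eta(\cdot+z)-\eta\|^2\le C\,\cT\min\{|z|^2,|z|\}$ for all $z\in\R^d$. Therefore
\[
\int|\zeta|^{3/2}|\widehat\eta(\zeta)|^2\,d\zeta
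=c\int\frac{\|\eta(\cdot+z)-\eta\|^2}{|z|^{d+3/2}}\,dz\le C\,\cT ,
\]
and \eqref{eta} follows.

(2) The inequality $\cT\le\cP(\Omega)$ is clear, and
$\cP(\Omega)\le2\|\chi-\eta\|^2+2\|\nabla\eta\|^2\le C\,\cT$. The isoperimetric inequality
for $G$ gives
\[
|\Omega|\le|G|+16\,\cT\le C\big(\cT^{d/(d-1)}+\cT\big).
\]
Hence $\cT\ge c\min\{|\Omega|,|\Omega|^{1-1/d}\}$, which implies the remaining bound.

(3) A change of variables yields
\[
\cP(\rho\Omega)=\rho^d\int\min\{\rho^{-2}|\zeta|^2,1\}\,|\widehat\chi(\zeta)|^2\,d\zeta
\le\rho^{d-2}\,\cP(\Omega).\qedhere
\]
\end{proof}

\section{Lower bounds of orders zero and one half}\label{sec-bounds}

In this section we prove estimates \eqref{intro-zero} and \eqref{intro-half}.

\subsection{Band-limited trial functions}
Let $n:=d-1$ and write $x=(t,x')\in\R\times\R^n$. The gradient and the divergence in $x'$
are denoted by $\nabla'$ and $\dv'$, and $\zeta'$ is the variable dual to $x'$. A subscript
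$t$ marks the section of a function or a set at fixed $t$. Let $\B$ be the unit ball
of $\R^n$, and let
\[
\cK:=\{v\in L^2(\R^n):\widehat v=0\text{ outside }\B\},\qquad
W(\xi):=1-|\xi|^2,\qquad y(\xi):=W(\xi)_+^{1/2}.
\]
Every operator $\sigma(x',D)$ on $\cK$ with a scalar or vector symbol $\sigma$, defined by
$\sigma(x',D)v=(2\pi)^{-n/2}\int_\B\sigma(x',\xi)e^{ix'\cdot\xi}\,\widehat v(\xi)\,d\xi$,
satisfies
\begin{equation}\label{hs}
\|\sigma(x',D)\|_\HS^2=(2\pi)^{-n}\int_{\R^n}\int_\B|\sigma(x',\xi)|^2\,d\xi\,dx' .
\end{equation}
We will also use the identities
\begin{equation}\label{consts}
L_{0,d}=\frac1\pi\,(2\pi)^{-n}\int_\B y\,d\xi,\qquad
L_{1/2,d}=\frac14\,(2\pi)^{-n}\int_\B W\,d\xi,
\end{equation}
which are obtained by integrating out one variable in \eqref{kroger}.

For $v\in H^1(\R^n)$ we put
$\mathfrak v_t[v]:=\int_{\R^n}\chi_t\,(|v|^2-|\nabla'v|^2)\,dx'$. Let $I$ be an open
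interval with $\Omega\subset I\times\R^n$. For $u\in H^1(I\times\R^n)$ and $\kappa\ge0$
one has
\begin{equation}\label{basic}
\int_\Omega\big(|\nabla u|^2-(1-\kappa^2)|u|^2\big)\,dx
\le\int_I\big(\|\partial_tu_t\|^2+\kappa^2\|u_t\|^2-\mathfrak v_t[u_t]\big)\,dt .
\end{equation}
Indeed, we have only added the integral of $|\partial_tu|^2+\kappa^2|u|^2$ over the
complement of $\Omega$.

\subsection{The counting function}
We first bound the amount by which P\'olya's inequality can fail.

\begin{theorem}\label{zero}
There is $C_1>0$, depending only on $d$, such that
$N_\Omega(1)\ge L_{0,d}|\Omega|-C_1\cP(\Omega)$.
\end{theorem}

\begin{proof}
Let $\mathsf V_t$ be the operator on $\cK$ defined by the form $\mathfrak v_t$. By
\eqref{hs} it is of trace class, with trace norm bounded uniformly in $t$. For every
bounded function $m\ge0$ on $\B$,
\begin{equation}\label{trV}
\tr\big(m(D)\mathsf V_t\big)=(2\pi)^{-n}\,|\Omega_t|\int_\B m\,W\,d\xi .
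\end{equation}
We split the argument into three steps.

{\bf Step 1.} We construct operators $\mathsf K_t\ge0$ on $\cK$ with
\begin{equation}\label{VK}
\mathsf V_t\le W(D)+\mathsf K_t .
\end{equation}
Take $\eta$ and $S$ from Proposition \ref{geom}, and let $v\in\cK$. Outside $S_t$ the
function $1-\eta_t$ equals $1-\chi_t\in\{0,1\}$ and has zero gradient. Hence
\begin{align*}
\mathfrak v_t[v]-\langle W(D)v,v\rangle
&=\int_{\R^n}(1-\chi_t)\big(|\nabla'v|^2-|v|^2\big)\,dx'\\
&\le\|\nabla'((1-\eta_t)v)\|^2-\|(1-\eta_t)v\|^2
+C\int_{S_t}\big(|v|^2+|\nabla'v|^2\big)\,dx' .
\end{align*}
Put $k(\xi):=(|\xi|^2-1)_+^{1/2}$. By Plancherel's theorem, the first two terms in the last
line add up to at most $\|k(D)((1-\eta_t)v)\|^2$. This equals $\|k(D)(\eta_tv)\|^2$, because
$k(D)v=0$. Thus \eqref{VK} holds with
\[
\langle\mathsf K_tv,v\rangle:=\|k(D)(\eta_tv)\|^2
+C\int_{S_t}\big(|v|^2+|\nabla'v|^2\big)\,dx' .
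\]

{\bf Step 2.} For $0<\delta<1$ let $m_\delta:=y^{-1}\mathbf 1_{\{|\xi|<1-\delta\}}$. We
claim that, uniformly in $\delta$,
\begin{equation}\label{trK}
\int_\R\tr\big(m_\delta(D)\mathsf K_t\big)\,dt\le C\,\cP(\Omega).
\end{equation}
By \eqref{hs}, the second term of $\mathsf K_t$ contributes at most
$C|S|\int_\B y^{-1}\,d\xi\le C|S|$. Computing the Hilbert--Schmidt norm from the kernel in
Fourier variables, we see that the first term contributes at most
\[
(2\pi)^{-n}\int_\R\int_{\R^n}|\widehat{\eta_t}(\zeta')|^2\,h(\zeta')\,d\zeta'\,dt,
\qquad h(\zeta'):=\int_\B\frac{(|\xi+\zeta'|^2-1)_+}{y(\xi)}\,d\xi .
\]
If $|\zeta'|\le1$, then the numerator in the definition of $h$ is at most $3|\zeta'|$, and
it vanishes unless $|\xi|>1-|\zeta'|$. The integral of $y^{-1}$ over this shell is at most
$C|\zeta'|^{1/2}$. If $|\zeta'|>1$, then the numerator is at most $3|\zeta'|^2$. Therefore
$h(\zeta')\le C(|\zeta'|^{3/2}+|\zeta'|^2)$. Now \eqref{trK} follows from Plancherel's
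theorem in $t$ and \eqref{eta}. The same computation without the weight $m_\delta$ shows
that $\tr\mathsf K_t$ is bounded in $t$.

{\bf Step 3.} We pass to finite matrices. Fix $\delta$, and intersect the ball
$\{|\xi|<1-\delta\}$ with the dyadic cubes of side $2^{-l}$. Let $P_l$ be the orthogonal
projection onto the space of functions whose Fourier transforms are constant on each of
these cells and vanish outside the ball. The normalized indicator functions of the cells
diagonalize $P_lW(D)P_l$, and the eigenvalues are the averages of $W$ over the cells.
Let $Y_l$ be the positive square root of this matrix. As $l\to\infty$, the operators
$Y_l^{-1}P_l$ remain bounded and converge strongly to $m_\delta(D)$.

On $\ran P_l$ we define
\[
B(t):=Y_l^{-1/2}P_l\mathsf V_tP_lY_l^{-1/2},\qquad
K(t):=Y_l^{-1/2}P_l\mathsf K_tP_lY_l^{-1/2}.
\]
Then $K\ge0$, and $B\le Y_l+K$ by \eqref{VK}. Choose a bounded interval $I=(a,b)$ such that
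$\Omega\subset I\times\R^n$. For $f\in H^1(I,\ran P_l)$ put $u_t:=Y_l^{-1/2}f(t)$. For this
$u$ and $\kappa=0$, the right-hand side of \eqref{basic} is the form $\mathfrak q[f]$ of
Proposition \ref{prufer} with $Y=Y_l$. Hence
\[
N_\Omega(1)\ge\frac1\pi\int_I\tr\big(Y_l^{-1}P_l(\mathsf V_t-\mathsf K_t)\big)\,dt .
\]
We let $l\to\infty$ using dominated convergence. By \eqref{trV} and \eqref{trK} we obtain
\[
N_\Omega(1)\ge\frac{|\Omega|}{\pi}\,(2\pi)^{-n}\int_{|\xi|<1-\delta}y\,d\xi-C\,\cP(\Omega).
\]
It remains to let $\delta\to0$ and to recall \eqref{consts}.
\end{proof}

\subsection{Moving frames and the Riesz mean of order one half}
We now deform the space $\cK$ by means of a vector field of the following kind.

\begin{hypothesis}\label{hypw}
The field $w\in H^1(\R^d,\R^n)$ satisfies $|w|\le1$ almost everywhere and
$\widehat w(\zeta)=0$ for $|\zeta'|<2$.
\end{hypothesis}

\begin{lemma}\label{frame}
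Assume Hypothesis \ref{hypw} and put $\beta:=(2\pi)^{-n}\int_\B\xi_1^2\,d\xi$. Then
\begin{equation}\label{framebound}
R_{1/2}(\Omega,1)\ge L_{1/2,d}|\Omega|
+\frac\beta4\Big(-2\int_\Omega\dv'w\,dx-\|\nabla w\|^2-2\|w\|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
The right-hand side is continuous in $w\in H^1$. Hypothesis \ref{hypw} is preserved under
mollification with a nonnegative kernel, and under multiplication by a cutoff function of
$t$ with values in $[0,1]$. So we may assume that $w$ belongs to all Sobolev spaces and
vanishes for large $|t|$.

{\bf Step 1.} We construct the frame. For $v\in\cK$ put
\[
T_tv:=w_t\cdot\nabla'v,\qquad A_tv:=v+T_tv .
\]
Then $\|T_t\|\le1$. The Fourier transform of $T_tv$ vanishes on $\B$, so $T_tv$ is
orthogonal to $\cK$. Thus $A_t^*A_t=I+T_t^*T_t$ and $\|A_t\|^2\le2$.

Let $P$ be an orthogonal projection of finite rank in $\cK$. On $\ran P$ define
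\[
M_t:=(I+PT_t^*T_tP)^{-1/2},\qquad \Phi_t:=A_tM_t .
\]
Each $\Phi_t$ is an isometry from $\ran P$ to $L^2(\R^n)$, and it depends smoothly on $t$
as a map into $H^1(\R^n)$. Denoting $t$-derivatives by a dot, we note that
$\Phi_t^*\dot\Phi_t$ is skew-Hermitian. Hence the solution of
$\dot O_t=-\Phi_t^*\dot\Phi_tO_t$, $O_0=I$, is unitary. The isometries $F_t:=\Phi_tO_t$ form
the parallel frame familiar from adiabatic theory, cf.\ \cite[Section II.4.2]{Ka}. They
satisfy
\[
\dot F_t=(I-\Phi_t\Phi_t^*)\dot\Phi_tO_t=(I-\Phi_t\Phi_t^*)\dot T_tM_tO_t,
\]
where we used that the range of $A_t\dot M_t$ lies in the range of $\Phi_t$. In particular,
\begin{equation}\label{Fdot}
F_t^*\dot F_t=0,\qquad\|\dot F_t\|_\HS\le\|\dot T_t\|_\HS .
\end{equation}

{\bf Step 2.} We apply the trace formula. For $f\in H^1(\R,\ran P)$ put $u_t:=F_tf(t)$.
Then $u\in H^1(\R^d)$ and $\|u_t\|=|f(t)|$. By \eqref{Fdot},
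\[
\|\partial_tu_t\|^2=|f'(t)|^2+\|\dot F_tf(t)\|^2 .
\]
Thus the right-hand side of \eqref{basic} with $I=\R$ is the form $\mathfrak s_\kappa[f]$
of Proposition \ref{trace}, with the potential given by
\[
\langle V(t)e,e\rangle=\mathfrak v_t[F_te]-\|\dot F_te\|^2,\qquad e\in\ran P .
\]
This potential is bounded and compactly supported. It follows that
$N_\Omega(1-\kappa^2)\ge\ind\mathfrak s_\kappa$ for all $\kappa\ge0$. Since $N_\Omega(\mu)=0$
for $\mu\le0$, we infer
\begin{equation}\label{RV}
R_{1/2}(\Omega,1)=\int_0^\infty N_\Omega(1-\kappa^2)\,d\kappa\ge\frac14\int_\R\tr V(t)\,dt .
\end{equation}

{\bf Step 3.} We estimate the trace. As $O_t$ is unitary,
\[
\tr V(t)=\|\chi_tA_tM_t\|_\HS^2-\|\chi_t\nabla'A_tM_t\|_\HS^2-\|\dot F_t\|_\HS^2 .
\]
Using $I-PT_t^*T_tP\le M_t^2\le I$, the bound $\|A_t\|^2\le2$, and \eqref{Fdot}, we get
\begin{equation}\label{trV2}
\tr V(t)\ge\|\chi_tA_tP\|_\HS^2-\|\chi_t\nabla'A_t\|_\HS^2
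-2\|T_t\|_\HS^2-\|\dot T_t\|_\HS^2 .
\end{equation}
We insert this in \eqref{RV} and let $P$ increase to the identity of $\cK$. By monotone
convergence, $P$ may then be omitted from \eqref{trV2}.

The four norms are given by \eqref{hs}. The symbols of $T_t$, $A_t$ and $\nabla'A_t$ are,
respectively,
\[
i\,w\cdot\xi,\qquad 1+i\,w\cdot\xi,\qquad
i\big(\xi+\nabla'(w\cdot\xi)\big)-(w\cdot\xi)\,\xi .
\]
For $\xi\in\B$, the squared modulus of the second symbol minus that of the third equals
\[
W(\xi)\big(1+(w\cdot\xi)^2\big)-2\,\xi\cdot\nabla'(w\cdot\xi)-|\nabla'(w\cdot\xi)|^2 .
\]
We drop the nonnegative term $W(\xi)(w\cdot\xi)^2$. Using \eqref{consts} and
$(2\pi)^{-n}\int_\B\xi_j\xi_l\,d\xi=\beta\delta_{jl}$, we obtain
\[
\|\chi_tA_t\|_\HS^2-\|\chi_t\nabla'A_t\|_\HS^2
\ge4L_{1/2,d}|\Omega_t|-2\beta\int_{\Omega_t}\dv'w_t\,dx'-\beta\|\nabla'w_t\|^2 .
\]
Moreover, $\|T_t\|_\HS^2=\beta\|w_t\|^2$ and $\|\dot T_t\|_\HS^2=\beta\|\partial_tw_t\|^2$.
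Integration in $t$ gives \eqref{framebound}.
\end{proof}

It remains to choose the field and the direction of the $t$-axis.

\begin{theorem}\label{half}
There is $c_1>0$, depending only on $d$, such that
$R_{1/2}(\Omega,1)\ge L_{1/2,d}|\Omega|+c_1\cP(\Omega)$.
\end{theorem}

\begin{proof}
Fix a smooth even function $\vartheta$ on $\R^n$ with $0\le\vartheta\le1$, equal to $0$
for $|\zeta'|\le2$ and to $1$ for $|\zeta'|\ge3$. For $0<\varepsilon\le1$ define the real
field $w\in H^1(\R^d,\R^n)$ by
\[
\widehat w(\zeta):=\varepsilon\,\frac{i\zeta'\,\vartheta(\zeta')}{2+|\zeta|^2}\,
\widehat\chi(\zeta).
\]
The kernel of $\nabla'(2-\Delta)^{-1}$ is integrable on $\R^d$, and $\vartheta$ is the
Fourier transform of a finite measure. Hence $|w|\le C\varepsilon$. We fix $\varepsilon$,
depending only on $d$, so that $|w|\le1$. Then Hypothesis \ref{hypw} holds. Put
\[
J:=\int_{\R^d}\frac{\vartheta(\zeta')\,|\zeta'|^2}{2+|\zeta|^2}\,
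|\widehat\chi(\zeta)|^2\,d\zeta .
\]
By Plancherel's theorem,
\[
-\int_\Omega\dv'w\,dx=\varepsilon J,\qquad
\|\nabla w\|^2+2\|w\|^2\le\varepsilon^2J\le\varepsilon J .
\]
So Lemma \ref{frame} gives $R_{1/2}(\Omega,1)\ge L_{1/2,d}|\Omega|+\beta\varepsilon J/4$.

Any of the $d$ coordinates may play the role of $t$. Let $J_1,\dots,J_d$ be the
corresponding values of $J$. If $|\zeta|>5$ and we omit a coordinate of $\zeta$ of smallest
modulus, then $|\zeta'|^2\ge|\zeta|^2/2>9$. For this choice, the weight in the definition
of $J$ is at least $1/3$ at $\zeta$. Therefore $J_1+\dots+J_d\ge\cT/3$. By Proposition
\ref{geom}\,(2), one of the $J_j$ is at least $c\,\cP(\Omega)$, which proves the theorem.
\end{proof}

\section{Riesz means of lower order and P\'olya's inequality for cylinders}\label{sec-main}

In this section we combine Theorems \ref{zero} and \ref{half}. With the constants from
these theorems we put
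\[
\delta_d:=\frac{c_1}{2C_1},\qquad \gamma_d:=\frac1{2(1+\delta_d)}\in\Big(0,\frac12\Big).
\]

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $d\ge2$. There is $c_d>0$ such that the following assertions hold for every bounded
open set $\Omega\subset\R^d$ and every $\lambda>0$.

(1) For all $\gamma\ge\gamma_d$,
\begin{equation}\label{mainineq}
R_\gamma(\Omega,\lambda)\ge L_{\gamma,d}\,|\Omega|\,\lambda^{\gamma+d/2}
\Big(1+\frac{c_d}{1+|\Omega|^{1/d}\lambda^{1/2}}\Big).
\end{equation}

(2) One has
\[
\delta_d\,N_\Omega(\lambda)+\lambda^{-1/2}R_{1/2}(\Omega,\lambda)
\ge\big(\delta_d\,L_{0,d}+L_{1/2,d}\big)\,|\Omega|\,\lambda^{d/2}.
\]
\end{theorem}

\begin{proof}
Since $N_\Omega(\lambda)=N_{\sqrt\lambda\,\Omega}(1)$, both inequalities are invariant under
scaling. Assertion (2) for $\lambda=1$ is immediate from Theorems \ref{zero} and \ref{half}.

To prove (1), we first take $\lambda=1$ and $\gamma=\gamma_d$. Put
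$D(\mu):=N_\Omega(\mu)-L_{0,d}|\Omega|\mu^{d/2}$. We apply Theorem \ref{zero} to the set
$\sqrt\mu\,\Omega$ and use Proposition \ref{geom}\,(3). This gives
\[
D(\mu)\ge-C_1\cP(\Omega),\qquad0<\mu\le1 .
\]
Replacing $N_\Omega(\mu)$ by $L_{0,d}|\Omega|\mu^{d/2}$ in \eqref{riesz} produces the
right-hand side of \eqref{kroger}. Also, $s^{\gamma-1}\ge s^{-1/2}$ for $0<s<1$. Hence,
by Theorem \ref{half},
\begin{align*}
\frac{R_\gamma(\Omega,1)-L_{\gamma,d}|\Omega|}{2\gamma}
&=\frac12\int_0^1s^{\gamma-1}D(1-s)\,ds\\
&=R_{1/2}(\Omega,1)-L_{1/2,d}|\Omega|
+\frac12\int_0^1\big(s^{\gamma-1}-s^{-1/2}\big)D(1-s)\,ds\\
&\ge\Big(c_1-C_1\Big(\frac1{2\gamma}-1\Big)\Big)\cP(\Omega)=\frac{c_1}2\,\cP(\Omega).
\end{align*}
All integrands here are bounded below by integrable functions, so the computation remains
valid if $N_\Omega$ takes the value $+\infty$. Proposition \ref{geom}\,(2) and scaling now
yield \eqref{mainineq} for $\gamma=\gamma_d$ and all $\lambda>0$.

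For $\gamma>\gamma_d$ we use the identity, cf.\ \cite{AL},
\[
R_\gamma(\Omega,\lambda)=\frac{\Gamma(\gamma+1)}{\Gamma(\gamma_d+1)\,\Gamma(\gamma-\gamma_d)}
\int_0^\lambda(\lambda-\mu)^{\gamma-\gamma_d-1}R_{\gamma_d}(\Omega,\mu)\,d\mu .
\]
The same identity holds for the right-hand sides of \eqref{kroger}. The factor in
parentheses in \eqref{mainineq} is a decreasing function of $\lambda$. Thus
\eqref{mainineq} holds for $\gamma$ with the same constant $c_d$.
\end{proof}

\begin{example}
For the cube $\Omega=(0,\ell)^d$, counting lattice points gives
$N_\Omega(\mu)\le L_{0,d}(\ell\sqrt\mu+\pi\sqrt d)^d$. Hence, for fixed $\gamma$,
\[
R_\gamma(\Omega,\lambda)\le L_{\gamma,d}\,|\Omega|\,\lambda^{\gamma+d/2}
\big(1+O(\ell^{-1}\lambda^{-1/2})\big),\qquad\ell^2\lambda\to\infty .
\]
So the order of the remainder in \eqref{mainineq} cannot be improved.\hfill$\Diamond$
\end{example}

\subsection{Cylinders with arbitrary base}
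We conclude with the case $m=1$ of Laptev's product theorem. To allow curved ends, we
combine his argument with the tiling argument of P\'olya and Kellner.

\begin{corollary}\label{cyl}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded open set. Let $\varphi:\Omega\to\R$ be
bounded and continuous, and let $\ell>0$. Then the set
\[
\mathcal Z:=\{(x,s)\in\Omega\times\R:\ \varphi(x)<s<\varphi(x)+\ell\}\subset\R^{d+1}
\]
satisfies, for all $\lambda>0$,
\[
N_{\mathcal Z}(\lambda)\ge L_{0,d+1}\,|\mathcal Z|\,\lambda^{(d+1)/2}
\Big(1+\frac{c_d}{1+|\Omega|^{1/d}\lambda^{1/2}}\Big).
\]
In particular, P\'olya's conjecture for Neumann eigenvalues holds for $\mathcal Z$.
\end{corollary}

\begin{proof}
Let $b:=\sup|\varphi|$. Take an integer $p$ so large that $L:=p\ell-2b>0$. The translates
of $\mathcal Z$ by $0,\ell,\dots,(p-1)\ell$ in the $s$-direction are disjoint. They cover
$\Omega\times(b,b+L)$ up to a null set.

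Consider the functions $u(x)\sin(\pi j(s-b)/L)$ on $\Omega\times(b,b+L)$, with
$u\in H^1(\Omega)$ and $j\ge1$, extended by zero to $\Omega\times\R$. Functions with
different $j$ are orthogonal both in $L^2$ and with respect to the Dirichlet integral.
We restrict them to the $p$ translates. Since the index is additive under orthogonal sums,
\[
p\,N_{\mathcal Z}(\lambda)\ge\sum_{j\ge1}N_\Omega\big(\lambda-(\pi j/L)^2\big)
\ge\frac L\pi\int_{\pi/L}^\infty N_\Omega(\lambda-\kappa^2)\,d\kappa .
\]
Dividing by $p$ and letting $p\to\infty$, we obtain
$N_{\mathcal Z}(\lambda)\ge\pi^{-1}\ell\,R_{1/2}(\Omega,\lambda)$. The assertion now follows
from \eqref{mainineq} with $\gamma=1/2$, because $L_{1/2,d}=\pi L_{0,d+1}$ and
$|\mathcal Z|=\ell|\Omega|$.
\end{proof}

\end{document}
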